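# The Critical Differentiability for Persistence of Quasi-periodic Invariant Tori under Rüssmann's Non-degeneracy Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we determine how many derivatives are needed for most quasi-periodic $n$-tori of a family of differential equations to persist when the frequency map is non-degenerate only in the sense of Rüssmann. The least sufficient integer is $n(n-1)/2+1$ for every $n\ge3$, and the critical Hölder exponent is $(n^2-n+1)/2$ for every $n\ge 4$. Below this exponent, for every non-degenerate one-parameter family, an arbitrarily small perturbation destroys the quasi-periodic motion for all parameters outside a set of arbitrarily small measure. It follows that Rüssmann's theorem for Hamiltonian systems with $d\ge4$ degrees of freedom fails in $C^l$ for $l<(d^2-3d+3)/2$.

## 1. Introduction

When an equilibrium undergoes a multiple Hopf bifurcation, the truncated normal form on the center manifold often has quasi-periodic invariant tori, and one wants to know whether the full system has them too. Two features make this a non-classical KAM problem. The center manifold is only finitely differentiable, and a model may have far fewer parameters than the tori have frequencies. Both features are already present in the equation on the torus itself,
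$$\dot\varphi=\omega(\xi)+f(\varphi,\xi),\qquad \varphi\in\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n,\quad \xi\in\Pi\subset\mathbb R^p. \tag{1.1}$$
Our aim is to find the differentiability of $f$ that is really needed for (1.1) to be quasi-periodic for most $\xi$.

The role of differentiability has mostly been studied when all frequencies can be adjusted. The theory of (1.1) with $n$ free parameters goes back to Arnol'd [1] and Moser [13]. There a little more than $n$ derivatives suffice for a prescribed frequency; see Pöschel [16] and Paulusch [14] for the borderline cases, and Wagener [25] for systems with normal variables. For Hamiltonian systems with $d$ degrees of freedom and Kolmogorov's non-degeneracy, $l>2d$ derivatives suffice [15, 20, 3, 11]. Cheng and Wang [6] showed that this cannot be lowered for a prescribed torus; see also [24]. All these exponents are linear in the dimension.

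With few parameters one assumes Rüssmann's condition, which in the analytic case says that the image of $\omega$ lies in no hyperplane through the origin [17, 5, 19, 22, 4]. Li and Shang [12] proved a finitely differentiable KAM theorem under a condition of this kind, for systems with normal variables and several time scales. If derivatives of $\omega$ up to order $\alpha$ are needed to span $\mathbb R^n$, they require
$$l>2(\alpha+1)(\iota+2)+\alpha\iota,\qquad \iota>\alpha n-1 .$$
For one parameter $\alpha\ge n-1$, so this is about $3n^3$ derivatives, and more than $52$ when $n=3$. To our knowledge it has not been known whether degeneracy costs any derivatives at all.

We show that it does, and we compute the cost. The critical exponent is
$$l_n=\frac{n^2-n+1}{2}.$$
The following heuristic count explains this number. A harmonic $A\cos(k\cdot\varphi)$ in the last equation of (1.1) shifts the last frequency by about $-A^2k_n/(2k\cdot\omega(\xi))$. For $p=1$ and $|k|\approx K$, the poles of these functions are about $K^{-n}$ apart. A $C^l$ perturbation can give each of the $K^{n-1}$ harmonics that resonate in a window of length $1/K$ an amplitude with $A^2=K^{1-n-2l}$. It can therefore bend the frequency curve by $K^{1-2l}$ on intervals of length $K^{-n}$. On such an interval the curve leaves its osculating hyperplane only by $K^{-n(n-1)}$. So for $l<l_n$ the perturbation may flatten the curve into a hyperplane. The tori are then lost because the perturbed frequency map violates Rüssmann's condition, although each single resonance remains very thin.

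Several tools are borrowed. We use analytic smoothing as in [13, 26], Rüssmann's bound for sums of small divisors [18], and Pöschel's device of solving a truncated conjugacy equation by contraction [16]. Measure estimates come from Kleinbock and Margulis [10]; for earlier uses of their work in KAM theory see [7]. The resonances are located as in the theory of regular systems [2], and signs are chosen at random as in [21]. The reduction to curves follows Pyartli and Sprindžuk [17, 23]. The last step, from a hyperplane to a resonance, is the one used by Sevryuk [22]. The new ingredients are the flattening construction and a KAM scheme that controls total variation in the parameter.

## 2. Statement of results

Throughout, $n\ge3$, $\Pi\subset\mathbb R^p$ is a compact box, and $\omega$ is of class $C^\infty$ near $\Pi$. For non-integer $l$, $C^l$ is the Hölder class. We put $\mathbf e=(0,\dots,0,1)\in\mathbb R^n$.

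**Definition 2.1.** Let $X=\omega+f$.

- A parameter $\xi$ is *quasi-periodic* if $X(\cdot,\xi)$ is conjugate, by a $C^1$ diffeomorphism of $\mathbb T^n$, to a constant Diophantine vector field.
- It is *locked* if there is a smooth function on $\mathbb T^n$ with non-empty zero set whose derivative along $X(\cdot,\xi)$ is negative on that set.

A locked flow has a trapping region and wandering points. It is therefore not even topologically conjugate to a linear flow, and it remains locked under $C^0$-small perturbations.

a) Assume

**(H1)** for every $\xi\in\Pi$, the vectors $\partial^\beta\omega(\xi)$, $|\beta|\ge0$, span $\mathbb R^n$;

**(H2)** the derivatives appearing below are continuous, and
$$|||f|||_l:=\sup_{\xi}\Big(\|f(\cdot,\xi)\|_{C^l}+\max_{|\beta|=1}\|\partial_\xi^\beta f(\cdot,\xi)\|_{C^{l-1}}+\max_{|\beta|\le n}\|\partial_\xi^\beta f(\cdot,\xi)\|_{C^0}\Big)\le M .$$

For $l>n$ this norm is dominated by the norm of $C^l(\mathbb T^n\times\Pi)$, and also by the norm of the space $C^{l,n}$ of [12]. In bifurcation problems the twist is small, and we also consider
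$$\dot\varphi=\omega_0+\delta\,[\omega(\xi)+f(\varphi,\xi)],\qquad 0<\delta\ll1, \tag{2.1}$$
under the assumption

**(H1)′** $\omega_0\ne0$, and for every $\xi\in\Pi$ the vectors $\omega_0$ and $\partial^\beta\omega(\xi)$, $|\beta|\ge1$, span $\mathbb R^n$.

**Theorem 1.** *Let $l>l_n$ if $n\ge4$, and $l>15/4$ if $n=3$. Assume (H1). For all $M,\gamma>0$ there is $\varepsilon>0$ such that, if $f$ satisfies (H2) and $\sup|f|\le\varepsilon$, then all $\xi\in\Pi$ outside a set of measure at most $\gamma$ are quasi-periodic for (1.1).*

*Under (H1)′ the same holds for (2.1) for all sufficiently small $\delta$, with $\varepsilon$ independent of $\delta$.*

b) The exponent cannot be lowered, for any non-degenerate curve.

**Theorem 2.** *Let $p=1$ and $0<l<l_n$, and assume (H1). For every $\varepsilon>0$ there is a real analytic function $F$ with $\|F\|_{C^l(\mathbb T^n\times\Pi)}<\varepsilon$ such that, for $f=F\mathbf e$, all $\xi\in\Pi$ outside a set of measure less than $\varepsilon$ are locked.*

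**Remark 2.1.** Since $l_n=\binom n2+\frac12$, most tori persist under $C^{\binom n2+1}$-small perturbations and need not persist under $C^{\binom n2}$-small ones, for every $n\ge3$. Frequency maps depending on only one of the parameters show that Theorem 1 is sharp in this sense for each $p$.

**Remark 2.2.** We do not decide the endpoint $l=l_n$. For $n=3$ we only locate the critical Hölder exponent in $[7/2,15/4]$. A particular frequency map with $p\ge2$ may need fewer derivatives.

c) After scaling, a non-resonant multiple Hopf bifurcation leads to a system
$$\dot I=\delta\,[A(\xi)I+g_1(I,\varphi,\xi)],\qquad \dot\varphi=\omega_0+\delta\,[\omega(\xi)+g_2(I,\varphi,\xi)],\qquad |I|\le1. \tag{2.2}$$

**Corollary 2.1.** *Let $A$ be smooth, with no eigenvalue on the imaginary axis, and let $r=\binom n2+1$. Assume either (H1)′, or $\omega_0=0$ and (H1). Given $\gamma>0$, if $\delta$ and $\|(g_1,g_2)\|_{C^r}$ are small enough, independently of each other, then (2.2) has a quasi-periodic invariant $n$-torus for all $\xi$ outside a set of measure $\gamma$. For $p=1$ and $\omega_0=0$, this is false with $C^{r-1}$ in place of $C^r$.*

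The elliptic normal directions and the different normal time scales allowed in [12] are not covered by this corollary.

**Corollary 2.2.** *Let $H_0(y,\xi)=y_1+\xi y_2+\dots+\xi^{n-1}y_n$, with actions $(y,\xi)\in\mathcal D=[-1,1]^n\times[0,1]$. This Hamiltonian satisfies Rüssmann's condition. For $l<l_n$ and $\varepsilon>0$ there is a smooth $H_1$ with $\|H_1\|_{C^l}<\varepsilon$ such that the orbits of $H_0+H_1$ that stay in $\mathbb T^{n+1}\times\mathcal D$ for all time fill a set of relative measure less than $\varepsilon$.*

With $d=n+1$ degrees of freedom, $l_n=(d^2-3d+3)/2$. For $d\ge7$ this exceeds the exponent $2d$ of the non-degenerate theory. We do not claim that it is optimal for Hamiltonian systems.

## 3. Approximation and normal form lemmas

a) We use Euclidean norms. For a function $P$ on $\mathbb T^n$, $\hat P_k$ are its Fourier coefficients and $\langle P\rangle$ is its mean. We write $|P|_0$ for its supremum on the real torus and $|P|_s$ for its supremum on $|\operatorname{Im}\theta|<s$. The symbol $D$ denotes differentiation in the angles, and $\Phi^*X=(D\Phi)^{-1}X\circ\Phi$.

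Fix an even smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $[-1,1]$. Let $S_K$ be the Fourier multiplier $\chi(|k|/K)$ in $\varphi$, and $T_h$ the multiplier $\chi(h\zeta)$ in $\xi\in\mathbb R$. These operators are uniformly bounded on $C^0$, and
$$|f-S_Kf|\le CK^{-l}\|f(\cdot,\xi)\|_{C^l},\qquad |f-T_hf|\le C_rh^r\sup|\partial_\xi^rf| .$$
We use Bernstein's inequalities freely. A bounded function with spectrum in $\{|k|\le K,\ |\zeta|\le1/h\}$ is entire, and is bounded by $e^{K|\operatorname{Im}\varphi|+|\operatorname{Im}\xi|/h}$ times its real supremum. A trigonometric polynomial of degree at most $N$ satisfies $|Du|_s\le CN|u|_s$.

b) Let $N\ge3$. Call $a\in\mathbb C^n$ *$(N,\sigma)$-nonresonant* if $|k\cdot\operatorname{Re}a|\ge\sigma$ for all integer vectors with $0<|k|\le2N$. For such $a$ put $m_k=1/(\mathrm ik\cdot a)$ if $0<|k|\le N$, and $m_k=0$ otherwise. Let $L_a$ be the Fourier multiplier $(m_k)$.

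The numbers $k\cdot\operatorname{Re}a$, $|k|\le N$, are $\sigma$-separated. Hence
$$\sum|m_k|^2\le C\sigma^{-2},\qquad \sum|m_k|\le C\sigma^{-1}\log N,\qquad |L_aP|_s\le C\sigma^{-1}|P|_s\quad(s\ge0). \tag{3.1}$$
The last inequality follows from the first by the Cauchy–Schwarz and Parseval inequalities on each torus $\operatorname{Im}\theta=\mathrm{const}$. For a vector field $P$ define
$$q(P)=\sum|m_k||\hat P_k|^2,\qquad Q_a(P)=\langle DP\,L_aP\rangle=-\sum_{0<|k|\le N}\frac{(k\cdot\hat P_k)\,\hat P_{-k}}{k\cdot a}.$$

**Lemma 1.** *Let $a$ be $(N,\sigma)$-nonresonant, $1/N\le s\le1$, and let $P$ be holomorphic with $|P|_s\le\mu$. Suppose that $\vartheta=N\mu/\sigma$ is smaller than a constant depending on $n$. Then there are $b\in\mathbb C^n$ and a trigonometric polynomial $u$ of degree at most $N$, with $|b|\le\mu$ and $|u|_{s/2}\le C\mu/\sigma$, such that $\phi=\mathrm{id}+u$ satisfies*
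$$u=L_aZ,\qquad b=\langle Z\rangle,\qquad Z=P\circ\phi-Du\,b, \tag{3.2}$$
$$\phi^*(a+P)=a+b+R,\qquad |R|_{s/4}\le C\mu s^{-n}e^{-Ns/8}. \tag{3.3}$$
*The objects $u,b,R$ are holomorphic in any parameter in which $a$ and $P$ are. They are parallel to $\mathbf e$ if $P$ is. If $a$ and $P$ are real, then so are they, and*
$$|u|_0\le C\big(q(P)\sigma^{-1}\log N\big)^{1/2},\qquad |b-\langle P\rangle-Q_a(P)|\le C\vartheta N q(P)\log N. \tag{3.4}$$

**Proof.** Regard (3.2) as a fixed point problem on the set $|u|_{s/2}\le C_1\mu/\sigma$, $|b|\le\mu$. There $|u|_{s/2}\le s/8$ and $|Du|_{s/2}\le CC_1\vartheta$, so $|Z|_{s/2}\le2\mu$. Also $\langle Z\rangle=\langle P\circ\phi\rangle$. By (3.1) the set is mapped into itself for a suitable $C_1$.

By Cauchy's and Bernstein's inequalities, $Z$ is $C\vartheta$-Lipschitz with respect to $\sigma|u|_{s/2}+|b|$. So the map is a contraction. Its iterates starting from zero converge uniformly, which gives the qualitative assertions.

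Let $\Gamma$ be the Fourier truncation to $|k|\le N$. By (3.2), $D\phi\,(a+b)=a+\Gamma(P\circ\phi)$. Thus $R=(D\phi)^{-1}(1-\Gamma)(P\circ\phi)$, and (3.3) follows from $|P\circ\phi|_{s/2}\le\mu$.

For real data let $w=\sum|m_k||\hat P_k|$ and $E=Z-P$. By (3.1), $w^2\le Cq(P)\sigma^{-1}\log N$. We have $|E|_0\le CN\mu|u|_0$, so $|u|_0\le w+C\vartheta|u|_0$ and hence $|u|_0\le2w$. Taylor's formula gives
$$b=\langle P\rangle+Q_a(P)+\langle DP\,L_aE\rangle+O(N^2\mu w^2).$$
Finally $|\langle DP\,L_aE\rangle|\le Nw|E|_0\le CN^2\mu w^2$. This proves (3.4). ∎

c) Put $\|P\|_r=\max_{i\le r}N^{-i}|D^iP|_0$. For a family $P(\xi)$, $\xi\in G\subset\mathbb R$, let $\operatorname{Var}_rP$ be the supremum of $\sum_i\|P(\xi_{i+1})-P(\xi_i)\|_r$ over finite increasing sequences in $G$. Write $\operatorname{Var}=\operatorname{Var}_0$.

**Lemma 2.** *Let real data $a(\xi),P(\xi)$, $\xi\in G$, satisfy the hypotheses of Lemma 1. Suppose that $\operatorname{Var}m_k\le C/\sigma$ for all $k$, and that $\operatorname{Var}_1P\le\Lambda\mu$ with $\Lambda\ge\max(1,N^n\vartheta^2)$. Then:*

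(i) $N\operatorname{Var}u\le C(\vartheta\Lambda+\vartheta N^{n/2}\Lambda^{1/2})\le C\Lambda$;

(ii) $\operatorname{Var}(b-\langle P\rangle)\le C\vartheta\mu\Lambda$;

(iii) *if $|W|_0\le\mu'$ and $\operatorname{Var}W\le\Lambda'\mu'$ with $\Lambda'\ge\Lambda$, then*
$$\operatorname{Var}\big\langle(\det(D\phi)D\phi-\mathrm{Id})W\big\rangle\le C\vartheta\mu'\Lambda'.$$

**Proof.** We may assume that $G$ is finite. Let $\Delta$ denote the difference between the values at two consecutive points of $G$.

For any family $W$ put $W_k^*=\max_G|\hat W_k|$. Bound $(W_k^*)^2$ by one value of $|\hat W_k|^2$ plus the variation of $|\hat W_k|^2$, and sum over $k$. The Cauchy–Schwarz and Parseval inequalities give
$$\sum_k(W_k^*)^2\le\max_G|W|_0\,\big(\max_G|W|_0+2\operatorname{Var}W\big). \tag{3.5}$$

From (3.2),
$$|\Delta Z|_0\le C\|\Delta P\|_1+CN\mu|\Delta u|_0+C\vartheta|\Delta b|,\qquad |\Delta b|\le|\Delta Z|_0 .$$
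With $U=\sigma\mu^{-1}\operatorname{Var}u$, this yields $\operatorname{Var}Z\le C\mu(\Lambda+\vartheta U)$. Since $u=L_aZ$, we have
$$\sigma\operatorname{Var}u\le C\operatorname{Var}Z+C\sum_{|k|\le N}Z_k^* .$$
So, by (3.5),
$$U\le C(\Lambda+\vartheta U)+CN^{n/2}(\Lambda+\vartheta U)^{1/2}.$$
Hence $U\le C(\Lambda+N^{n/2}\Lambda^{1/2}+N^n\vartheta)$, and the last term is at most the second. As $N\operatorname{Var}u=\vartheta U$, this proves (i), and also $\operatorname{Var}Z\le C\Lambda\mu$.

Let $W$ be a scalar family with the bounds in (iii). Then $\langle W\partial_iu\rangle=\sum \mathrm ik_im_k\hat Z_k\hat W_{-k}$. By (3.5),
$$\operatorname{Var}\langle W\partial_iu\rangle\le\frac{CN}{\sigma}\Big(\sum_kZ_k^*W_{-k}^*+\mu'\operatorname{Var}Z+\mu\operatorname{Var}W\Big)\le C\vartheta\mu'\Lambda'. \tag{3.6}$$

The matrix in (iii) is a polynomial in $Du$ without constant term. Its linear part is handled by (3.6). The other terms contribute at most $C\vartheta\mu'N\operatorname{Var}u+C\vartheta^2\operatorname{Var}W$. This proves (iii).

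Finally,
$$b-\langle P\rangle=-\langle P\operatorname{div}u\rangle+\langle E_2\rangle,\qquad E_2=P\circ\phi-P-DP\,u,$$
and $|\Delta E_2|_0\le C\vartheta\|\Delta P\|_1+C\vartheta\mu N|\Delta u|_0$. So (ii) follows from (3.6) and (i). ∎

d) Both theorems use the following scales, where $\eta>0$ is small and $K_0$ is large in terms of $\eta$:
$$K_{j+1}=K_j^{1+10\eta},\qquad N_j=K_j^{1+\eta},\qquad \sigma_j=K_j^{1-n-n\eta},\qquad h_j=K_j^{-n-2n\eta}.$$
Thus $\sigma_jN_j^{n-1}=K_j^{-\eta}$ and $N_jh_j/\sigma_j=K_j^{-(n-1)\eta}$.

Let $X(\varphi,\xi)$ be a real entire family of vector fields and $G\subset\mathbb R$ a compact set. A *normalization of level $j$* of $X$ over $G$ is a triple $\Phi(\theta,\xi)$, $a(\xi)$, $R(\theta,\xi)$ with these properties. The three maps are holomorphic for $|\operatorname{Im}\theta|<1/K_j$, $\operatorname{dist}(\xi,G)<h_j$, and real for real arguments. The maps $\Phi-\mathrm{id}$ and $R$ are periodic. On this domain $\Phi^*X=a+R$, and
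$$|R|\le e^{-K_j^{\eta/2}},\qquad |D\Phi-\mathrm{Id}|\le\tfrac14-K_j^{-\eta},\qquad |\partial_\xi\Phi|\le(K_jh_j)^{-1},\qquad |a'|\le K_j^\eta. \tag{3.7}$$

For such a $\Phi$ and $\operatorname{dist}(\xi,G)<h_j/8$ we have
$$\big|\big\langle(D\Phi)^{-1}e^{\mathrm ik\cdot\Phi}\big\rangle\big|\le2e^{-|k|/(4K_j)}. \tag{3.8}$$
To see this, move the integration to $\operatorname{Im}\theta=k/(2K_j|k|)$. There (3.7) gives $\operatorname{Im}(k\cdot\Phi)\ge(\frac38-\frac18)|k|/K_j$.

**Lemma 3.** *Let $(\Phi,a,R)$ be a normalization of level $j-1$ of $X$ over $G$. Let $a$ be $(N_j,2\sigma_j)$-nonresonant on a compact set $G'\subset G$. Let $g$ be real entire. Suppose that $\mu\le K_j^{-n-1/4}$, that $|R|\le\mu/2$, and that $|g|\le\mu/4$ for $|\operatorname{Im}\varphi|\le12/K_j$, $|\operatorname{Im}\xi|\le2h_j$.*

*Then Lemma 1 applies to $a$ and $P=R+\Phi^*g$ for $\operatorname{dist}(\xi,G')<2h_j$, with $N=N_j$, $\sigma=\sigma_j$ and $s=8/K_j$. If $\phi,b,R_+$ are its output, then $(\Phi\circ\phi,a+b,R_+)$ is a normalization of level $j$ of $X+g$ over $G'$. On its domain,*
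$$N_j|\Phi\circ\phi-\Phi|+|D(\Phi\circ\phi)-D\Phi|\le C\vartheta\le K_j^{-1/5}. \tag{3.9}$$

**Proof.** The vector $a(\xi)$ is $(N_j,\sigma_j)$-nonresonant because $4N_jh_jK_j^\eta\le\sigma_j$. For $|\operatorname{Im}\theta|<s$,
$$|\operatorname{Im}\Phi|\le\tfrac54s+2h_j/(K_{j-1}h_{j-1})\le12/K_j .$$
So $|P|_s\le\mu$. Also $\vartheta\le K_j^{(n+1)\eta-1/4}$, so Lemma 1 applies.

For $|\operatorname{Im}\theta|<s/2$ and $\operatorname{dist}(\xi,G')<2h_j$ we have $|\Phi\circ\phi-\Phi|\le C\vartheta/N_j$ and $|b|\le\mu$. Cauchy's inequalities on the smaller domain give (3.9), and
$$|\partial_\xi(\Phi\circ\phi-\Phi)|\le C\vartheta/(N_jh_j),\qquad |b'|\le1 .$$
Together with (3.3), these imply (3.7) at level $j$. ∎

In the next two sections, $A\lesssim B$ means $A\le CK^{C'\eta}B$, where **$C'$ depends only on $n$** and $C$ is independent of $j$ and $K_0$. A quantity is *negligible* if it is $O(K^{-r})$ for every $r$. We take $K=K_j$ in Section 4 and $K=K_0$ in Section 5. We always choose $\eta$ first and $K_0$ afterwards.

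## 4. Proof of Theorem 1

a) **Outline of the proof.** The theorem reduces to a statement about curves.

**Proposition 4.1.** *Let $l$ be as in Theorem 1. Let $\omega$ and $f$ be defined for all $\xi\in\mathbb R$, with $\omega$ bounded, $|||f|||_l\le M$, and*
$$|\omega^{(i)}|\le M\ \ (1\le i\le n),\qquad \max_{0\le i<n}|v\cdot\omega^{(i)}(\xi)|\ge\frac{|v|}M\ \ (v\in\mathbb R^n,\ -1\le\xi\le2). \tag{4.1}$$
*For every $\gamma>0$ there is $\varepsilon=\varepsilon(n,l,M,\gamma)>0$ such that, if $\sup|f|\le\varepsilon$, then all $\xi\in[0,1]$ outside a set of measure $\gamma$ are quasi-periodic.*

The size of $\omega$ itself does not enter. We shall keep the successive frequency curves $C^{n-1}$-close to $\omega$, so that Lemma A.2 applies at every step. Pointwise bounds on the frequency corrections are too weak for this. Instead we show that the correction at scale $K$ has total variation about $K^{n+1-2l}$, and we convert this into a $C^{n-1}$ bound by discarding a few more parameters.

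b) **Iteration Lemma.** Decreasing $l$, we may assume $l<n(n-1)$. The hypothesis on $l$ says exactly that $2l>n^2-n+1$ and $4l>n^2+2n$. So we can fix $d>0$ and $0<c<1/4$ with
$$3n-1-2l+4c\le d\le2l-(n^2-n+1)-4c. \tag{4.2}$$
We take $\eta$ small compared with $c$.

Let $X=\omega+f$ and $X_j=S_{K_j}T_{h_j}X$. Then $X_j-X_{j-1}=g_j+\tilde g_j$, where
$$g_j=(S_{K_j}-S_{K_{j-1}})T_{h_j}f,\qquad \tilde g_j=S_{K_{j-1}}(T_{h_j}-T_{h_{j-1}})X .$$
The function $g_j$ contains only harmonics with $|k|\ge K_{j-1}/2$. For $|\operatorname{Im}\varphi|\le12/K_j$ and $|\operatorname{Im}\xi|\le2h_j$,
$$|g_j|\le CK_{j-1}^{-l},\qquad |\partial_\xi g_j|\le CK_{j-1}^{1-l},\qquad |\tilde g_j|\le Ch_{j-1}^n. \tag{4.3}$$
Put $\mu_j=C_0K_{j-1}^{-l}$ with $C_0$ large, and
$$\vartheta_j=N_j\mu_j/\sigma_j\lesssim K^{n-l},\qquad \Lambda_j=N_jK_j^d .$$
Since $l>n+\frac12$, we have $\mu_j\le K_j^{-n-1/4}$.

At level $0$ take $G_0=[0,1]$, $\Phi_0=\mathrm{id}$, $a_0=\rho_0=T_{h_0}\omega$ and $R_0=S_{K_0}T_{h_0}f$. This is a normalization of $X_0$ if $\varepsilon$ is small in terms of $K_0$. Moreover $\|\rho_0-\omega\|_{C^{n-1}}\le Ch_0$.

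**Lemma 4 (Iteration Lemma).** *There is $c'>0$ such that, if $K_0$ is large, then for every $j\ge1$ there are a compact set $G_j\subset G_{j-1}$, a normalization $(\Phi_j,a_j,R_j)$ of level $j$ of $X_j$ over $G_j$, and a curve $\rho_j\in C^{n-1}(\mathbb R)$, with the following properties.*

(j.1) *$\rho_j=a_j$ on $G_j$, $\ \|\rho_j-\rho_{j-1}\|_{C^{n-1}}\le K_j^{-c}$, and $\operatorname{meas}(G_{j-1}\setminus G_j)\le K_j^{-c'}$.*

(j.2) *$\operatorname{Var}_2\Phi_j\le K_j^d$ over $G_j$, where the norm is taken with $N=N_j$.*

(j.3) *The normalization comes from the preceding one by Lemma 3 with $\mu=\mu_j$. The data of this step satisfy the hypotheses of Lemma 2 over $G_j$ with $\Lambda=\Lambda_j$.*

c) **Proof of Proposition 4.1 and Theorem 1.** For large $K_0$, the complement of $\bigcap G_j$ in $[0,1]$ has measure less than $\gamma$. Let $\xi\in\bigcap G_j$. By (3.9), $\Phi_j$ converges in $C^1(\mathbb T^n)$ to a map $\Phi$ with $|D\Phi-\mathrm{Id}|\le1/4$, which is therefore a diffeomorphism. Also $a_j\to a$, $R_j\to0$ and $X_j\to X$, so $\Phi^*X=a$. For $0<|k|\le2N_j$,
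$$|k\cdot a|\ge2\sigma_j-2N_j\sum_{i\ge j}\mu_i\ge\sigma_j .$$
Hence $a$ is Diophantine. This proves the proposition.

Now assume (H1), and move a given interior point of $\Pi$ to the origin. The Taylor series of the components of $\omega$ are linearly independent. Order the exponents lexicographically, beginning with the last coordinate. Gaussian elimination gives $n$ linear combinations of the components whose least exponents $\beta^1,\dots,\beta^n$ are distinct.

Let $b\ge2$ be an integer larger than all their entries, and put $\xi(t)=(t,t^b,\dots,t^{b^{p-1}})$. Along this curve the $i$-th combination vanishes to the exact order $\sum_\nu\beta^i_\nu b^{\nu-1}$, and these orders are distinct. So the Wronskian of $\omega(\xi(t))$ is not flat at $t=0$: its leading coefficient is a non-zero multiple of a Vandermonde determinant.

Use the local coordinates $\xi=\xi(t)+(0,z)$, $z\in\mathbb R^{p-1}$. Some $t$-derivative of the Wronskian in $t$ is non-zero near the origin, so the Wronskian vanishes there only on a null set.

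Up to measure $\gamma/2$, we can therefore cover $\Pi$ by finitely many small coordinate boxes such that the Wronskian has no zeros on their threefold enlargements. Rescale $t$ and cut off outside the enlargements. Then Proposition 4.1 applies on each $t$-line, with uniform constants, and Fubini's theorem gives the first assertion. (The set of quasi-periodic parameters is a projection of a Borel subset of a Polish space, so it is Lebesgue measurable.)

Under (H1)′, rescale time so that the frequency map becomes $\omega_0/\delta+\omega$. Apply the preceding argument to $(1,\pi\omega)$, where $\pi$ is the projection onto $\omega_0^\perp$. This map satisfies (H1), and its Wronskian is a non-zero multiple of $\det(\omega_0,\partial_t\omega,\dots,\partial_t^{n-1}\omega)$. On each enlarged box, (4.1) therefore holds for $\omega_0/\delta+\omega$ uniformly for small $\delta$. When cutting off we leave the constant $\omega_0/\delta$ unchanged. The second assertion follows. ∎

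d) **Proof of the Iteration Lemma.** Suppose that the levels up to $j-1$ have been constructed. The norms $\|\cdot\|_r$ are taken with $N=N_j$; they only decrease when $N$ increases.

d1) *The new normalization.* By (j.1) at the earlier levels, $\rho_{j-1}$ is $C^{n-1}$-close to $\omega$. Let $G'$ be the part of $G_{j-1}$ where $a_{j-1}=\rho_{j-1}$ is $(N_j,2\sigma_j)$-nonresonant. From now on all variations are taken over $G'$. Lemma A.2 gives
$$\operatorname{meas}(G_{j-1}\setminus G')\le CK^{-c_1\eta},\qquad \operatorname{Var}m_k\le C/\sigma_j .$$
Apply Lemma 3 with $g=g_j+\tilde g_j$. We get $\Phi_j=\Phi_{j-1}\circ\phi_j$, $\phi_j=\mathrm{id}+u_j$, and $a_j=a_{j-1}+b_j$. The perturbation in this step is
$$P=W+\tilde P,\qquad W=\Phi_{j-1}^*g_j,\qquad \tilde P=R_{j-1}+\Phi_{j-1}^*\tilde g_j .$$

d2) *Variation of the transformation.* A function that is holomorphic and bounded by $\epsilon$ on the complex $2h_j$-neighbourhood of $G'$ is $C\epsilon/h_j$-Lipschitz on $G'$. So (4.3) and (3.7) give
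$$\operatorname{Var}_1\tilde P\le Ch_{j-1}^n/h_j\lesssim K^{-n(n-1)}. \tag{4.4}$$
By Cauchy's inequality, $\|D\Phi_{j-1}\|_2\le C$ and $\|g_j\|_2\le C\mu_j$. The chain rule then gives
$$\|\Delta W\|_1\le C\|\Delta g_j\|_1+C\mu_jN_j\|\Delta\Phi_{j-1}\|_2 .$$
By (4.3) and the induction hypothesis, $\operatorname{Var}_1W\le C\mu_jN_jK_{j-1}^d\le\mu_j\Lambda_j/2$. Hence $\operatorname{Var}_1P\le\mu_j\Lambda_j$. By (4.2),
$$N_j^n\vartheta_j^2/\Lambda_j\lesssim K^{3n-1-2l-d}\le K^{-4c}.$$
This proves (j.3), and Lemma 2(i) gives $\operatorname{Var}u_j\le C(\vartheta_j+K^{-c})K^d$. Again by the chain rule and Bernstein's inequality,
$$\|\Delta\Phi_j\|_2\le C\|\Delta\Phi_{j-1}\|_2+C|\Delta u_j|_0 .$$
So $\operatorname{Var}_2\Phi_j\le CK_{j-1}^d+C(\vartheta_j+K^{-c})K^d\le K^d$, which is (j.2).

d3) *Variation of the frequency correction.* Write
$$b_j=(b_j-\langle P\rangle)+\langle\tilde P\rangle+\langle W\rangle .$$
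The first two terms are controlled by Lemma 2(ii) and (4.4). If $j=1$, then $\langle W\rangle=0$.

If $j\ge2$, put $Y=\Phi_{j-2}^*g_j$, so that $W=\phi_{j-1}^*Y$. The harmonics of $g_j$ satisfy $|k|\ge K_{j-2}^{1+10\eta}/2$. By (3.8), $\langle Y\rangle$ is negligible on the complex $2h_j$-neighbourhood of $G'$, so its variation is negligible too. For real $\xi$, a change of variables gives
$$\langle Y\rangle=\big\langle\det(D\phi_{j-1})\,D\phi_{j-1}\,W\big\rangle .$$
Lemma 2(iii), applied to step $j-1$, yields $\operatorname{Var}(\langle Y\rangle-\langle W\rangle)\le C\vartheta_{j-1}\mu_j\Lambda_j$. Altogether, by (4.2),
$$\operatorname{Var}b_j\lesssim K^{n+1+d-2l}+K^{-n(n-1)}\le2K^{-n(n-2)-4c}.$$

d4) *The new frequency curve.* Apply Lemma A.1 to $b_j$ with $h=h_j$ and $V=K^{-n(n-2)-3c}$. It gives a compact set $G_j\subset G'$, whose complement in $G'$ has measure at most a fixed negative power of $K$. It also gives a function $\tilde b_j$ equal to $b_j$ on $G_j$, with
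$$\|\tilde b_j\|_{C^{n-1}}\lesssim\mu_j+K^{-3c}.$$
Then $\rho_j=\rho_{j-1}+\tilde b_j$ satisfies (j.1). ∎

## 5. Proofs of Theorem 2 and the corollaries

a) **The Flattening Lemma.** Write $\omega=(\omega^\flat,\omega_n)$ with $\omega^\flat\in\mathbb R^{n-1}$. We call $\omega+F\mathbf e$ *integrable* on an interval if there is a smooth family of diffeomorphisms $\Phi(\theta,\xi)=\theta+v(\theta,\xi)\mathbf e$ with
$$\Phi^*(\omega+F\mathbf e)=(\omega^\flat(\xi),\rho(\xi)).$$
We call it *flat* there if, in addition, $\rho=\mathbf r\cdot\omega^\flat$ for a constant vector $\mathbf r$.

**Lemma 5 (Flattening Lemma).** *For $l<l_n$ there is $\kappa_0=\kappa_0(n,l)>0$ with the following property. Let $\omega$ be smooth near a compact interval $J$, and suppose that the Wronskians of $\omega$ and of $\omega^\flat$ have no zeros in $J$. For every $\varepsilon>0$ there is a smooth $F$, supported in $\mathbb T^n\times\operatorname{int}J$, such that:*

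- *$\|F\|_{C^l}<\varepsilon$;*
- *$\omega+F\mathbf e$ is integrable on finitely many disjoint compact subintervals of total length greater than $\operatorname{meas}J-\varepsilon$;*
- *it is flat on some of them, of total length at least $\kappa_0\operatorname{meas}J$.*

b) **Proof of Theorem 2.** The map $\omega^\flat$ satisfies (H1) in $\mathbb R^{n-1}$. As in Section 4c, the zeros of its Wronskian have finite order, so there are finitely many of them. Discard small neighbourhoods of these zeros.

Suppose that the current family is integrable on finitely many disjoint intervals. On each of them that is not yet flat, pass to the coordinates in which the field is $(\omega^\flat,\rho)$. The Wronskian of $(\omega^\flat,\rho)$ is $\mathcal L\rho$, where $\mathcal L$ is a linear differential operator with non-vanishing leading coefficient. Solve $\mathcal L\rho_*=1$. By Sard's theorem, $\mathcal L(\rho+t\rho_*)$ has finitely many zeros for arbitrarily small $t$.

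Add $t\rho_*\mathbf e$, cut off near the endpoints. Discard small neighbourhoods of the endpoints and of these zeros, and apply Lemma 5 on the remaining intervals. Push-forward by the fixed family $\Phi$ is bounded on $C^l$, and it preserves the direction $\mathbf e$ and supports in $\xi$.

Thus an arbitrarily $C^l$-small perturbation multiplies the total length of the non-flat intervals by at most $1-\kappa_0/2$, while an arbitrarily small length is discarded. After finitely many rounds the family is flat on intervals of total length greater than $\operatorname{meas}\Pi-\varepsilon/2$.

On a flat interval choose $k\in\mathbb Z^n$ with $k_n>0$ and $-k^\flat/k_n$ very close to $\mathbf r$. Then choose $\beta>0$ very small. In the coordinates in which the field is $(\omega^\flat,\mathbf r\cdot\omega^\flat)$, add
$$\big[-(\mathbf r+k^\flat/k_n)\cdot\omega^\flat(\xi)+\beta\sin(k\cdot\theta)\big]\mathbf e,$$
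cut off near the endpoints. On a slightly smaller interval, $z=k\cdot\theta$ satisfies
$$\dot z=k_n\beta\sin z. \tag{5.1}$$
These parameters are locked, as the function $\cos z$ shows. Locking on finitely many compact intervals is a $C^0$-open condition. So we may finally replace the smooth perturbation by a real analytic approximation. ∎

c) **Proof of the Flattening Lemma.** It suffices to find $F$ supported in an arbitrarily small neighbourhood of $J$, since we may start from a slightly shorter interval. Extend $\omega$ smoothly with compact support. Constants $C$ may now depend on $\omega$, $J$ and $\eta$, and $o(1)$ refers to $K=K_0\to\infty$. Put
$$j_*=8n^2(n+1),\qquad \epsilon_j=K^{-n(n-1)-j/4},\qquad \ell_0=K^{-n-n\eta},\qquad \ell_j=K_{j-1}^{-n-3n\eta}\quad(j\ge1).$$
We use only the levels $j\le j_*$, so $K_j\lesssim K$. Note that
$$\epsilon_0/K=K^{-2l_n},\qquad l_n\ge n+\tfrac12 .$$
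With the absolute constant $C_*$ of Lemma A.3, let
$$\nu=\lceil\eta\log K\rceil,\qquad \kappa=e^{-1/\eta}/(2C_*).$$
Then $C_*^\nu\lesssim1$ and $(2C_*\kappa)^\nu\le1/K$.

Let $G_j$ be the set of $\xi\in J$ at which $\omega$ is $(N_i,3\sigma_i)$-nonresonant for $1\le i\le j$. Let $U_j$ be its real open $h_j$-neighbourhood. By Lemma A.2, $\operatorname{meas}(J\setminus G_{j_*})=o(1)$.

c1) *The induction.* Divide $J$ into equal intervals of length comparable to $\ell_0$, and call this collection $B_0$. The Wronskian of $\omega^\flat$ is non-zero. So on each interval there is a bounded constant vector $\mathbf r$ such that $\omega_n-\mathbf r\cdot\omega^\flat$ and its first $n-2$ derivatives vanish at the center. Hence
$$|\omega_n-\mathbf r\cdot\omega^\flat|\le C\ell_0^{n-1}\le\epsilon_0/2 .$$
The piecewise constant function $\mathbf r$ is now fixed.

We construct functions $F_1,\dots,F_{j_*}$. With $T=T_{h_0}$, put $X_j=T(\omega+(F_1+\dots+F_j)\mathbf e)$. At level $0$ take $\Phi_0=\mathrm{id}$, $a_0=T\omega$ and $R_0=0$. At level $j$ we require the following.

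**(A)** $F_j$ is a trigonometric polynomial in $\varphi$ of degree at most $K_j$. It satisfies $\|F_j\|_{C^r}\lesssim K^r(\epsilon_{j-1}/K)^{1/2}$ for $r\le n^2$, and $|\partial_\xi^rF_j|\le C_rK^{r+C}$ for all $r$.

**(B)** $X_j$ has a normalization $(\Phi_j,a_j,R_j)$ of level $j$ over $G_j$, with $\Phi_j-\mathrm{id}$, $a_j-a_0$ and $R_j$ parallel to $\mathbf e$. On $U_j$,
$$K|\Phi_j-\mathrm{id}|_0+|D\Phi_j-\mathrm{Id}|_0\lesssim K^{(n+1)/2-l_n},\qquad |a_j-\omega|\lesssim K^{-l_n}.$$

**(C)** There is a collection $B_j$ of disjoint intervals of length $2\kappa^2\ell_j$, each contained in an interval of $B_{j-1}$, with $\operatorname{meas}B_j\ge\kappa^2\operatorname{meas}B_{j-1}$. The last component $\rho_j$ of $a_j$ satisfies
$$|\rho_j-\mathbf r\cdot\omega^\flat|\le\epsilon_j\qquad\text{on }B_j\cap U_j .$$

The differences $T\omega-\omega$ and $TF_j-F_j$ are negligible. In particular, the estimates in (B) and (C) hold at level $0$. Assume them at level $j-1$, and write $\epsilon=\epsilon_{j-1}$, $\ell=\ell_j$ and $\mu=(\epsilon/K)^{1/2}\le K^{-l_n}$.

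c2) *Choice of the harmonics.* Divide $\mathbb R$ into cells $I$ of length $\ell$ with centers $\xi_I$. Put $t=t_I=(\xi-\xi_I)/(\kappa\ell)$. The *core* of $I$ is the interval $|t|\le\kappa$.

Let $H=K_{j-1}^{1+5\eta}$. Call $I$ *admissible* if it lies in an interval of $B_{j-1}$, meets $G_{j-1}$, and each of the $2\nu$ intervals
$$\Big|t-1-\frac{2i-1}{4\nu}\Big|\le\frac1{16\nu},\qquad i=1,\dots,2\nu, \tag{5.2}$$
contains a point to which Lemma A.4 applies.

The points of $J$ to which that lemma does not apply have measure $o(1/\log K)$. So the cells in $J$ that fail the last condition have total length $o(1)$. Since also $\ell=o(\ell_{j-1})$, the admissible cells have total length $\operatorname{meas}B_{j-1}-o(1)$. Let $B_j$ consist of their cores. It has the size required in (C).

Let $I$ be admissible. Apply Lemma A.4 in the $i$-th interval (5.2), with the sign $(-1)^{i+1}$. We obtain $k=k(I,i)$ and a zero $\xi_k$ of $k\cdot\omega$ such that, in a neighbourhood of $I$ of fixed size,
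$$H\le|k|\le K_j,\qquad k_n\asymp|k|\asymp(-1)^{i+1}k\cdot\omega' .$$
Since $H^{-n}/\ell=K_{j-1}^{-2n\eta}$, the $t$-coordinates $t_1<\dots<t_{2\nu}$ of these zeros lie in $[1,2]$ and are $1/(4\nu)$-separated.

The function $\mathcal E=\rho_{j-1}-\mathbf r\cdot\omega^\flat$ is bounded by $\epsilon$ on $I$. The function $\rho_{j-1}$ is holomorphic and bounded on the disc of radius $h_{j-1}/2$ about $\xi_I$, and $\ell/h_{j-1}=K_{j-1}^{-n\eta}$. So a Taylor polynomial, of degree depending only on $n$ and $\eta$, approximates $\mathcal E$ on $I$ to within $\epsilon/K$. By equivalence of norms on polynomials of that degree, there are a constant $C_1$ and a real polynomial $g_I(t)$, bounded by $1$ on the complex unit disc, with
$$|\mathcal E+C_1\epsilon g_I|\le\epsilon/K\qquad\text{on }I. \tag{5.3}$$

Lemma A.3 gives a rational function $\mathcal S_I=\sum_ic_i/(t-t_i)$ associated with $g_I$. On the core of $I$ it satisfies $|\mathcal S_I-g_I|\le1/K$. On the core of a cell $m\ge1$ cells away, $|t|\ge m/(2\kappa)$, so $|\mathcal S_I|\le1/(Km^2)$. Put $\chi_I=\chi(K(\xi-\xi_I))$. It follows that
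$$\Big|\sum_{I'}\chi_{I'}^2\,\mathcal S_{I'}-g_I\Big|\le C/K\qquad\text{on the core of }I, \tag{5.4}$$
where the sum runs over the admissible cells.

Now define $A_{I,i}>0$ and $F_j$ by
$$A_{I,i}^2=-2C_1\epsilon\kappa\ell\,c_i\,\frac{k\cdot\omega'(\xi_k)}{k_n},\qquad F_j=\sum_{I,i}\pm A_{I,i}\,\chi_I(\xi)\cos(k(I,i)\cdot\varphi). \tag{5.5}$$
The first expression is positive because $(-1)^ic_i>0$. We have $A_{I,i}^2\lesssim\epsilon K^{-n}$. At a given $\xi$, at most $C\nu/(K\ell)\lesssim K^{n-1}$ terms are present. So the sum of their squared amplitudes is $\lesssim\mu^2$.

Choose the signs independently at random. At a fixed point, a derivative of $F_j$ of order $r\le n^2$ is a sum of independent signs whose squared coefficients add up to $\lesssim K^{2r}\mu^2$. By Hoeffding's inequality, it exceeds $\log K$ times the square root of this bound with negligible probability. All derivatives of order at most $n^2+1$ are trivially bounded by a power of $K$, so it suffices to test a net of polynomial cardinality. Hence some choice of signs gives (A).

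The vectors $k$ present at a given $\xi$ are pairwise distinct. Indeed, $k\cdot\omega$ is strictly monotone near $\xi$, and the zeros $\xi_k$ are distinct. No two of them are opposite, because $k_n>0$. Thus every Fourier coefficient of $F_j$ has squared modulus $\lesssim\epsilon K^{-n}$.

c3) *The frequency shift.* By (B), $a_{j-1}$ is $(N_j,2\sigma_j)$-nonresonant on $G_j$. So Lemma 3 applies to $g=TF_j\mathbf e$, with a bound $\lesssim\mu$, and gives the normalization of level $j$.

Let $\xi\in U_j$ and $a=a_{j-1}(\xi)$. By (3.1),
$$q(F_j\mathbf e)\lesssim\epsilon K^{-n}K^{n-1}=\mu^2 .$$
Write $P=F_j\mathbf e+\tilde P$. By (A) and (B), $|\tilde P|_0\lesssim\mu K^{(n+1)/2-l_n}$. Therefore
$$q(\tilde P)\le|\tilde P|_0^2/\sigma_j\lesssim\mu^2K^{2n-2l_n}\le\mu^2/K .$$
In particular $q(P)\lesssim\mu^2$, and (3.4) gives $|u|_0\lesssim\mu K^{(n-1)/2}$. Together with Bernstein's inequality and $|b|\lesssim\mu$, this proves (B) at level $j$.

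Next we compute $b$. Note that $K\mu^2=\epsilon$. There are four errors to estimate.

- The mean $\langle P\rangle$ is negligible, by (3.7), (3.8) and $|k|\ge H$.
- The error in the second estimate of (3.4) is $\lesssim K^{n-l_n}\epsilon$.
- By the Cauchy–Schwarz inequality, $|Q_a(P)-Q_a(F_j\mathbf e)|\lesssim K\mu\cdot\mu K^{-1/2}$.
- Replacing $a$ by $\omega(\xi)$ changes each divisor by a relative amount $\lesssim K^{n-l_n}$, hence changes $Q_a(F_j\mathbf e)$ by $\lesssim K^{n-l_n}\epsilon$.

Since $l_n-n\ge1/2$, we obtain
$$\Big|\rho_j-\rho_{j-1}+\sum_{I,i}\frac{A_{I,i}^2\chi_I^2\,k_n}{2\,k\cdot\omega(\xi)}\Big|\lesssim\epsilon K^{-1/2}. \tag{5.6}$$
On the support of $\chi_I$,
$$\frac1{k\cdot\omega(\xi)}=\frac1{k\cdot\omega'(\xi_k)(\xi-\xi_k)}+O(1/|k|).$$
The remainders contribute $\lesssim\mu^2=\epsilon/K$ to the sum in (5.6). By (5.5), the principal parts add up to $-C_1\epsilon\sum_I\chi_I^2\mathcal S_I$.

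Now (5.3) and (5.4) give, on $B_j\cap U_j$,
$$|\rho_j-\mathbf r\cdot\omega^\flat|=|\mathcal E+\rho_j-\rho_{j-1}|\lesssim\epsilon K^{-1/2}.$$
For small $\eta$ and large $K$ this is at most $\epsilon K^{-1/4}=\epsilon_j$. This proves (C) and completes the induction.

c4) *Removal of the last error.* By (A) and interpolation,
$$\Big\|\sum_jF_j\Big\|_{C^l}\lesssim K^{l-l_n}.$$
This tends to zero if $\eta$ is small in terms of $n$ and $l$. Let $X=\omega+\sum_jF_j\mathbf e$, and abbreviate $h=h_{j_*}$ and $\Phi=\Phi_{j_*}$.

Divide $\mathbb R$ into cells of length $h/4$, and keep those that lie in $J$ and meet $G_{j_*}$. Their total length is $\operatorname{meas}J-o(1)$. Since $h=o(\ell_{j_*})$, those contained in $B_{j_*}$ have total length at least $\kappa^{2j_*}\operatorname{meas}J-o(1)$.

On each cell kept, define $Y$ by $\Phi^*Y=(\omega^\flat,\tilde\rho)$. Here $\tilde\rho=\mathbf r\cdot\omega^\flat$ if the cell lies in $B_{j_*}$, and $\tilde\rho=\rho_{j_*}$ otherwise. Then $Y-X$ is parallel to $\mathbf e$, and $|Y-X|\le C\epsilon_{j_*}$.

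Rescale the angles by $K_{j_*}$ and the parameter by $1/h$. By (3.7) and Cauchy's inequalities, the rescaled $\Phi$ and its inverse have derivatives of every positive order bounded independently of $K$. The same holds for $X$ and $Y$ as functions of the rescaled variables. Interpolating between $C^0$ and $C^{2n^2}$, we find that the rescaled derivatives of $Y-X$ of order at most $n^2$ are $O(\epsilon_{j_*}^{1/2})$.

Multiply $Y-X$ by a cut-off function that is supported inside the cell and equals $1$ on a fixed proportion of it, as close to one as we like. Add all these terms to $X$. In the original variables their sum has $C^{n^2}$ norm at most
$$C\epsilon_{j_*}^{1/2}h^{-n^2}\le CK^{-n^2(n+1)}K^{n^2(n+1/2)}=o(1).$$
The resulting family equals $Y$ wherever a cut-off function equals $1$. It is integrable on those intervals, and flat on the ones inside $B_{j_*}$. The lemma follows with $\kappa_0=\kappa^{2j_*}/4$, which depends only on $n$ and $l$. ∎

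d) **Proof of Corollary 2.1.** Rescale time by $\delta$ and adjoin the equation $\dot\xi=0$. Compose the parameter with a smooth map $\mathbb T^p\to\Pi$ that sends a box diffeomorphically onto all but a small part of $\Pi$. For $g_1=g_2=0$, the set $\{I=0\}$ is then a closed invariant manifold with at most linear tangential growth. It is $r$-normally hyperbolic for the time-$t_0$ map if $t_0$ is large.

These unperturbed maps depend on $\delta$ only through a translation of $\mathbb T^n$, so they lie in a compact family. In a frame rotating with velocity $\omega_0/\delta$, one sees that the perturbed maps are $C^r$-close to them uniformly in $\delta$.

By [9, Theorem 4.1], a compact $r$-normally hyperbolic manifold persists under $C^r$-small perturbations, is locally unique, and varies continuously in $C^r$. So (2.2) has an invariant graph $I=\psi(\varphi,\xi)$ with $\psi$ small in $C^r$. Theorem 1 applies on this graph, with $f=g_2(\psi,\varphi,\xi)$.

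For the last assertion take $g_1=0$ and $g_2=F\mathbf e$ from Theorem 2. Every compact invariant set lies in $\{I=0\}$, so this is the only invariant $n$-torus. It is locked for most $\xi$. ∎

**Proof of Corollary 2.2.** The components of $\nabla H_0$ are linearly independent polynomials, so Rüssmann's condition holds. Let $F$ be the smooth function constructed in b) for $\omega=(1,\xi,\dots,\xi^{n-1})$, before the analytic approximation, and put $H_1=y_nF(\varphi,\xi)$.

Then $\xi$ is a first integral and $\dot\varphi=\omega(\xi)+F\mathbf e$. By Poincaré's recurrence theorem, almost every point whose orbit stays in $\mathbb T^{n+1}\times\mathcal D$ is recurrent. For the parameters at which (5.1) holds, recurrent points satisfy $\sin z=0$ and form a null set. The remaining parameters have measure less than $\varepsilon$. ∎

## Appendix

### A.1. An extension lemma

**Lemma A.1.** *Let $0<\eta<1$ and $m=\lceil(n+2)/\eta\rceil$, and let $h$ be small. Let $G\subset[0,1]$ be compact. Let $b$ be holomorphic and bounded by $\mu\le1$ on the complex $h$-neighbourhood of $G$, and real on the real axis. Suppose that $\operatorname{Var}b\le V$ over $G$, where $V\ge h^n$. Then there are a compact set $G^*\subset G$ and a function $\tilde b\in C^\infty(\mathbb R)$ equal to $b$ on $G^*$, with*
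$$\operatorname{meas}(G\setminus G^*)\le Ch^{\eta/m},\qquad \|\tilde b\|_{C^{n-1}}\le C(\mu+Vh^{2-n-n\eta}).$$

**Proof.** Put $\lambda=Vh^{-\eta}$ and $r=h^{1+\eta}$. Remove from $G$ every $\xi$ for which $|b(\xi)-b(\xi')|>\lambda|\xi-\xi'|$ for some $\xi'\in G$. Disjoint intervals with such endpoints have total length at most $V/\lambda$. By Vitali's covering lemma we have removed measure at most $5h^\eta$. On the remaining compact set $G_1$, the function $b$ is $\lambda$-Lipschitz.

Extend $b|_{G_1}$ componentwise to $\mathbb R$, keeping the Lipschitz constant and the bound, and mollify at scale $r$. The result $b_1$ satisfies
$$|b_1|\le C\mu,\qquad |b_1^{(i)}|\le C\lambda r^{1-i}\ \ (i\ge1),\qquad |b_1-b|\le C\lambda r\ \text{ on }G_1 .$$

Divide $\mathbb R$ into closed cells of length $r$. Keep those in which $G_1$ has relative measure at least $h^{\eta/m}$, and let $G^*$ be the part of $G_1$ in them. Each such cell contains points $\xi_1,\dots,\xi_m\in G_1$ with mutual distances at least $h^{\eta/m}r/(2m)$. Lagrange interpolation at these points, with Hermite's remainder formula, gives for complex $|\xi-\xi_1|\le4r$
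$$|b(\xi)-b(\xi_1)|\le Ch^{-\eta}\lambda r+C(r/h)^m\le Ch^{-\eta}\lambda r .$$
By Cauchy's inequality, $|(b-b_1)^{(i)}|\le Ch^{-\eta}\lambda r^{1-i}$ for $0\le i<n$, within distance $r$ of the cells kept.

Take $\tilde b=b_1+\psi\,(b-b_1)$, where $\psi$ equals $1$ on these cells, is supported within distance $r$ of them, and satisfies $|\psi^{(i)}|\le Cr^{-i}$. ∎

### A.2. Measure estimates

A function $g$ is *$(C,\alpha)$-good* on an interval if, for every subinterval $B$ and every $\epsilon>0$,
$$\operatorname{meas}\{\xi\in B:|g|<\epsilon\}\le C\big(\epsilon/\sup\nolimits_B|g|\big)^\alpha\operatorname{meas}B .$$
This property is preserved under multiplication by constants and under maxima of absolute values. We use two results of Kleinbock and Margulis.

- [10, Lemma 3.3] If $|g^{(i)}|\le A_1$ for $i\le m$ and $|g^{(m)}|\ge A_2>0$ on an interval, where $m\ge1$, then $g$ is $(C,1/m)$-good there, with $C=C(m,A_1,A_2)$.
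- [10, Theorem 5.2] Let $B$ be an interval, $\tilde B$ its concentric $3^n$-fold enlargement, $0<\varrho\le1/n$, and $\mathsf h:\tilde B\to GL_n(\mathbb R)$. Use maximum norms. Suppose that, for every non-zero exterior product $w$ of integer vectors, $\|\mathsf h(\xi)w\|$ is $(C,\alpha)$-good on $\tilde B$ and has supremum at least $\varrho$ on $B$. Then, for $\epsilon\le\varrho$, the set of $\xi\in B$ for which $\mathsf h(\xi)\mathbb Z^n$ has a non-zero vector of norm less than $\epsilon$ has measure at most $C_nC(\epsilon/\varrho)^\alpha\operatorname{meas}B$.

**Lemma A.2.** *Assume (4.1), and let $\sigma\le1\le N$. There are positive constants $\epsilon_1,c_1,C$, depending only on $n$ and $M$, such that the following hold whenever $\|\rho-\omega\|_{C^{n-1}}\le\epsilon_1$.*

(i) *The set of $\xi\in[0,1]$ at which $\rho$ is not $(N,\sigma)$-nonresonant has measure at most $C(\sigma N^{n-1})^{c_1}$.*

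(ii) *For $k\in\mathbb Z^n\setminus\{0\}$, the variation of $1/(k\cdot\rho)$ over $\{\xi\in[0,1]:|k\cdot\rho|\ge\sigma\}$ is at most $C/\sigma$.*

**Proof.** Cover $[0,1]$ by boundedly many short intervals $B$, of length depending on $n$ and $M$, and take $\epsilon_1$ small. For each unit vector $v$, the function $g=v\cdot\rho$ then satisfies $|g^{(m)}|\ge1/(2M)$ on $\tilde B$ for some $m<n$. Its derivatives of orders $1,\dots,n-1$ are bounded. In particular, $\sup_B|g|$ is bounded below.

Either $\sup|g|\le2\inf|g|$ on $\tilde B$, or else $m\ge1$ and $g$ is bounded by a uniform constant. In both cases $g$ is $(C,1/(n-1))$-good on $\tilde B$.

Taking $v$ orthogonal to $\omega',\dots,\omega^{(n-1)}$ in (4.1) shows that $|\omega|\ge1/M$. So, after relabelling, the first component of $\rho$ has no zero in $\tilde B$. We may assume that $\epsilon=(\sigma(2N)^{n-1})^{1/n}$ is small. Put
$$\mathsf h(\xi)k=\epsilon\Big(\frac{k\cdot\rho(\xi)}\sigma,\frac{k_2}{2N},\dots,\frac{k_n}{2N}\Big).$$

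Let $w$ be a non-zero product of $i\ge1$ integer vectors. The coordinates of $\mathsf h(\xi)w$ that do not involve the first index are constant. The others have the form $(2N/\epsilon)^{n-i}\,v\cdot\rho(\xi)$ with $v\in\mathbb Z^n$. Every coordinate of $w$ occurs, up to sign, as an entry of one of these vectors $v$, so they are not all zero. The hypotheses of the quoted theorem therefore hold with uniform constants. A resonance gives a lattice vector of norm less than $2\epsilon$, and (i) follows.

For (ii) take $v=k/|k|$. If $m\ge1$, then $k\cdot\rho$ has at most $n-1$ intervals of monotonicity in $B$, and each contributes at most $4/\sigma$. If $m=0$, then $1/(k\cdot\rho)$ has bounded derivative on $B$. Passing from one piece to the next costs at most $2/\sigma$. ∎

### A.3. Rational approximation with prescribed poles

**Lemma A.3.** *There is an absolute constant $C_*\ge4$ with the following property. Let $t_1<\dots<t_{2\nu}$ be $1/(4\nu)$-separated points of $[1,2]$. Let $g$ be a real polynomial with $|g|\le1$ on the complex unit disc. Then there is $\mathcal S(t)=\sum_ic_i/(t-t_i)$, with $0<(-1)^ic_i\le C_*^\nu$, such that*
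$$|\mathcal S-g|\le(C_*|t|)^\nu\quad\text{for }|t|\le\tfrac12,\qquad |\mathcal S|\le(C_*/|t|)^\nu\quad\text{for }|t|\ge4 .$$

**Proof.** Let $\mathcal P=\prod_i(t-t_i)$, and let $\mathcal T$ be the Taylor polynomial of degree $\nu-1$ of $g\mathcal P$ at $0$. All Taylor coefficients of $g\mathcal P$ are bounded by $9^\nu$, so $|\mathcal T(t)|<18^\nu|t|^\nu$ for $|t|\ge1$. Put
$$\mathcal S=(\mathcal T+18^\nu t^\nu)/\mathcal P .$$
The numerator is positive on $[1,2]$. So the residue $c_i$ has the sign of $\mathcal P'(t_i)$, which is $(-1)^i$. The bound on $c_i$ follows from
$$|\mathcal P'(t_i)|\ge(4\nu)^{1-2\nu}(i-1)!\,(2\nu-i)!\ge C^{-\nu}.$$
For $|t|\le1/2$, use $|\mathcal P|\ge4^{-\nu}$ and $|g\mathcal P-\mathcal T|\le2\cdot9^\nu|t|^\nu$. For $|t|\ge4$, use $|\mathcal P|\ge(|t|/2)^{2\nu}$. ∎

### A.4. Distribution of resonances

**Lemma A.4.** *Let $\omega$ and $J$ be as in Lemma 5. Let $H$ be large and $\Theta=\exp\sqrt{\log H}$. Suppose that $\xi\in J$ and that $\omega(\xi)$ is $(H,H^{1-n}/\Theta)$-nonresonant. For either choice of sign there are $k\in\mathbb Z^n$ and a zero $\xi_k$ of $k\cdot\omega$, with $|\xi_k-\xi|\le H^{-n}$, such that*
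$$k_n\asymp|k|\asymp\pm k\cdot\omega'\asymp\Theta^nH$$
*in a neighbourhood of $\xi$ whose size is independent of $H$. The points of $J$ that violate the hypothesis have measure $o(1/\log H)$.*

**Proof.** The last assertion follows from Lemma A.2(i), after rescaling $J$.

The convex body
$$\mathcal B=\{v:|v|\le H,\ |v\cdot\omega(\xi)|\le H^{1-n}\}$$
has volume bounded below. Its first minimum with respect to $\mathbb Z^n$ is at least $1/\Theta$. By Minkowski's second theorem, its last minimum is at most $C\Theta^{n-1}$. Hence every translate of $C\Theta^{n-1}\mathcal B$, with a larger $C$, contains an integer point.

Since $n\ge3$ and the Wronskian of $\omega^\flat$ does not vanish, the vectors $\omega(\xi)$, $\omega'(\xi)$ and $\mathbf e$ are linearly independent. So there is a uniformly bounded $v$ with
$$v\cdot\omega(\xi)=0,\qquad v\cdot\omega'(\xi)=\pm1,\qquad v_n=1 .$$
Take an integer point $k\in\Theta^nHv+C\Theta^{n-1}\mathcal B$. It has the stated size properties, and $|k\cdot\omega(\xi)|\le C\Theta^{n-1}H^{1-n}$. Therefore $k\cdot\omega$ has a zero within $CH^{-n}/\Theta\le H^{-n}$ of $\xi$. ∎
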